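\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title{Galois groups of Gaudin models with many Bethe roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\Lg}{{}^L\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathbf d}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Sbar}{\overline S}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\begin{document}

\begin{abstract}
We study the spectrum of the Gaudin model as a branched covering of the configuration space, for any simple Lie algebra and any highest weights taken from a fixed finite set. We assume only that the number of Bethe roots of each color is large. We show that the irreducible components of the spectrum correspond to those subalgebras of the Langlands dual Lie algebra which contain the principal $\mathfrak{sl}_2$ and are compatible with the weights. On each component, taken modulo diagram automorphisms, the Galois group acts as the full symmetric group. In particular, the Galois group of the Gaudin eigenvalues is the full symmetric group unless all the weights lie in one of a few explicit subspaces. As applications, we obtain the irreducibility of the characteristic polynomials of the quadratic Hamiltonians and compute the Galois groups of osculating Schubert problems in the same range.
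\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gaudin model}
Let $\g$ be a complex semisimple Lie algebra with Cartan subalgebra $\h$ and simple roots $\alpha_i$, $i\in I$. A \emph{datum} $\dd=(\lambda_1,\dots,\lambda_n;\mu)$ is a collection of dominant weights whose \emph{depth}
\[
\delta=\lambda_1+\dots+\lambda_n-\mu=\sum_{i\in I}l_i\alpha_i
\]
has nonnegative integer coordinates. In the Bethe ansatz, $l_i$ is the number of Bethe roots of color $i$. We put $l(\dd)=\min_i l_i$.

For pairwise distinct $z_1,\dots,z_n\in\C$, the commutative \emph{Gaudin algebra} acts on
\[
\mathcal V(\dd)=\Hom_\g(V_\mu,V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}).
\]
It contains the Hamiltonians $H_a=\sum_{b\ne a}\Omega_{ab}/(z_a-z_b)$, where $\Omega$ is the Casimir tensor. As $z$ varies, its joint eigenvalues form a branched covering $S(\dd)$ of the configuration space, of degree $\dim\mathcal V(\dd)$. We call it the \emph{spectrum}. By \cite{FFR,R2}, its points are the monodromy-free opers for the Langlands dual Lie algebra $\Lg$ with prescribed residues. The \emph{Galois group} of $\dd$ is the monodromy group of $S(\dd)$. Equivalently, it is the Galois group of the extension of $\C(z_1,\dots,z_n)$ generated by all the eigenvalues.

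\subsection{Monodromy of the spectrum}
The monodromy along real paths is given by the cactus group action on crystals. This was proved in \cite{R1} for $\mathfrak{sl}_2$, by White \cite{Wh} in type $A$, and by Halacheva, Kamnitzer, Rybnikov and Weekes \cite{HKRW} in general. Liao and Rybnikov \cite{LR} analyzed this action on standard Young tableaux. They deduced that, for tensor powers of the vector representation of $\mathfrak{gl}_d$, the Galois group contains the alternating group unless $\mu$ is a hook or is self-transpose. They also point out that for general weights the cactus group gives only a small part of the Galois group. For $\mathfrak{sl}_2$ and arbitrary weights, irreducibility of the spectrum amounts to the theorem of Liu and Osserman \cite{LO} on pure-cycle Hurwitz spaces.

For general $\g$ and general weights there are two new difficulties. First, the spectrum with four marked points, including $\infty$, is a curve of large degree whose monodromy is unknown, so there is no evident base for an induction. Second, the spectrum can be reducible for arbitrarily large $n$, because some opers come from smaller groups. The self-dual spaces of polynomials of \cite{LMV}, their $G_2$ analogues \cite{BM} and the folded opers of \cite{Zv} are of this kind.

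\subsection{Main results}
For $M\subset I$, let $2\rho_M$ be the sum of the positive roots supported in $M$. For a partition $\pi$ of the set $I$, put
\[
U_\pi=\{x\in\h^*\mid \langle x,\alpha_i^\vee\rangle=\langle x,\alpha_j^\vee\rangle\text{ whenever $i,j$ are in the same part}\}.
\]
We call $\pi$ \emph{admissible} if $\rho_M\in U_\pi$ for all $M\in\pi$. Admissible partitions index the subalgebras $\Lg_\pi\subset\Lg$ containing a fixed principal $\mathfrak{sl}_2$. The Langlands dual $\g_\pi$ of $\Lg_\pi$ has weight space $U_\pi$ and simple roots $2\rho_M$, $M\in\pi$. For simple $\g$, the admissible partitions are the following \cite{Dy}:
\begin{enumerate}
\item the partition with one part, for which $U_\pi=\C\rho$ and $\g_\pi=\mathfrak{sl}_2$;
\item the partition into the orbits of a (possibly trivial) group of diagram automorphisms;
\item $\{1,3\},\{2\}$ in type $C_3$ and $\{1,3,4,6\},\{2,5\}$ in type $A_6$, for which $\g_\pi$ has type $G_2$.
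\end{enumerate}
An admissible $\pi$ is \emph{compatible} with $\dd$ if $\dd$ is also a datum for $\g_\pi$, that is, if all $\lambda_a\in U_\pi$ and $\delta\in\bigoplus_{M\in\pi}\mathbb Z\cdot2\rho_M$. We call a dominant weight \emph{faithful} if it is nonzero on each simple factor of $\g$.

\medskip

\noindent\textbf{Theorem A.} \emph{Let $\g$ be semisimple and let $\Lambda$ be a finite set of faithful weights. There is $N=N(\g,\Lambda)$ with the following property. If all $\lambda_a\in\Lambda$ and $l(\dd)\ge N$, then the irreducible components $O_\pi$ of $S(\dd)$ are in bijection with the partitions $\pi$ compatible with $\dd$. A general oper in $O_\pi$ reduces to $\Lg_\pi$ and to no smaller $\Lg_{\pi'}$.}

\medskip

Let $\Gamma_\pi$ be the group of diagram automorphisms of $\g_\pi$ fixing $\mu$ and all $\lambda_a$. It acts freely on the sheets of $O_\pi$ and commutes with the Galois group.

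\medskip

\noindent\textbf{Theorem B.} \emph{Let $\g$ be simple and let $\Lambda$ be a finite set of nonzero dominant weights. There is $N=N(\g,\Lambda)$ such that the following holds whenever all $\lambda_a\in\Lambda$ and $l(\dd)\ge N$.
\begin{enumerate}
\item For each compatible $\pi$, the Galois group induces the full symmetric group on the set of $\Gamma_\pi$-orbits of sheets of $O_\pi$.
\item If the weights $\lambda_1,\dots,\lambda_n,\mu$ do not all lie in one subspace $U_\pi\ne\h^*$ with $\pi$ admissible, then the Galois group is the full symmetric group of degree $\dim\mathcal V(\dd)$.
\end{enumerate}}

\medskip

For example, let $\g$ be of type $E_8$, and consider the invariants in $V_\lambda^{\otimes 2k}$ for large $k$. If $\lambda$ is not a multiple of $\rho$, the Galois group is the full symmetric group. If $\lambda=\rho$, the spectrum has exactly two components, and the degree of the smaller one is the $k$-th Catalan number.

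\medskip

\noindent\textbf{Remark.} The bound $N$ depends neither on $n$ nor on $\mu$, but our proof gives no explicit value for it. For the vector representation of $\mathfrak{gl}_d$ our condition reads $\mu_d\ge N$. So Theorem~B sharpens the Galois group statement of \cite{LR} for these shapes, but does not contain it for the others.

\medskip

The outline of the proof is borrowed from the Conway--Parker theorem on Hurwitz spaces (see \cite[Appendix]{FV}). We show that a prescribed piece can be split off from any large component, and that two components become equal after a suitable piece is added. Most of the work lies in the first assertion. Averages of Casimir eigenvalues over a component satisfy polynomial identities, as in the trace test of \cite{SVW}. These identities force every large component to contain a large Cartan product. Next to such a product there are far fewer Bethe roots than marked points, and the no-monodromy equations can be analyzed by a dimension count. The admissible partitions come out of this count. For Theorem~B we use Harris's method \cite{Ha} of proving double transitivity and finding a transposition. Both are obtained by applying the preceding results to a direct sum of two Lie algebras.

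\subsection{Application to the quadratic Hamiltonians}
The simplicity of the spectrum proved in \cite{R2} uses all the higher Hamiltonians. In our range a single quadratic one suffices.

\medskip

\noindent\textbf{Theorem C.} \emph{In the situation of Theorem~B(2), for a suitable $N(\g,\Lambda)$, the characteristic polynomial of each $H_a$ on $\mathcal V(\dd)$ is irreducible over $\C(z_1,\dots,z_n)$ and has full symmetric Galois group. In particular, $H_a$ has simple spectrum for generic $z$.}

\subsection{Application to Schubert calculus}
Galois groups of Schubert problems with general flags are studied in \cite{SW,LR}. We can treat the much smaller family of flags osculating a rational normal curve. Call a partition $\kappa$ with at most $d$ rows \emph{self-dual} if $\kappa_i+\kappa_{d+1-i}$ does not depend on $i$.

\medskip

\noindent\textbf{Theorem D.} \emph{Fix $d\ge2$ and a finite set $\Lambda$ of nonempty partitions with fewer than $d$ rows. There is $N$ with the following property. Let $\lambda^{(1)},\dots,\lambda^{(n)}\in\Lambda$, and let $\mu$ be a partition of $\sum_a|\lambda^{(a)}|$ fitting in a $d\times m$ rectangle, such that
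\[
\sum_{j\le i}\Big(\sum_a\lambda^{(a)}_j-\mu_j\Big)\ge N\qquad(1\le i<d).
\]
If $d\ge3$, assume that one of these $n+1$ partitions is not self-dual. Then the Schubert problem in $\mathrm{Gr}(d,d+m)$ given by the $\lambda^{(a)}$ and the complement of $\mu$ has full symmetric Galois group, even over the family of osculating flags.}

\subsection{Organization of the paper}
Section~\ref{se:prelim} collects the known facts that we use. Section~\ref{se:means} contains the identities for averages, and Section~\ref{se:cartan} produces the Cartan products. Section~\ref{se:dilute} contains the dimension count. Theorems~A and~B are proved in Sections~\ref{se:A} and~\ref{se:B}, and Theorems~C and~D in Section~\ref{se:app}.

\section{Gaudin spectrum and its degenerations}\label{se:prelim}

\subsection{Notation}
We write $P$ and $Q$ for the weight and root lattices, $Q_+$ for the monoid generated by the $\alpha_i$, and $W$ for the Weyl group. We put $w\cdot x=w(x+\rho)-\rho$ and $\nu^*=-w_0\nu$. The Killing form gives a scalar product $(\,,)$ and the Casimir eigenvalue $C(x)=(x,x+2\rho)$. The indices $a$ are the \emph{legs} of a datum, and $\mu$ is its \emph{output}. We use three standard facts on tensor products.
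\begin{itemize}
\item[(T1)] If $V_\kappa\subset V_\nu\otimes V_\lambda$, then $\kappa-\nu$ is a weight of $V_\lambda$. If all Dynkin labels of $\nu$ and $\lambda$ are large in terms of $\delta\in Q_+$, then $V_{\nu+\lambda-\delta}\subset V_\nu\otimes V_\lambda$.
\item[(T2)] The dominant conjugate of $\nu+w\lambda$ is the highest weight of a summand of $V_\nu\otimes V_\lambda$, for every $w\in W$ \cite{Ku}.
\item[(T3)] If $\lambda$ is faithful, then any finite collection of modules $V_\gamma$ with $\gamma\in Q$ occurs in a single positive tensor power of $V_\lambda$. Indeed, they all occur in $V_{2k\rho}^{\otimes2}$ for large $k$, and $V_{2k\rho}$ occurs in a tensor power of $V_\lambda$.
\end{itemize}

\subsection{Opers}
The Lie algebra $\Lg$ has Cartan subalgebra $\h^*$ and Chevalley generators $e_i,f_i$. Let $p_{-1}=\sum f_i$, $2\rho$, $p_1$ be its principal $\mathfrak{sl}_2$-triple. An oper in the coordinate $u$ has a canonical form $\partial_u+p_{-1}+v(u)$, where $v$ takes values in the centralizer of $p_1$. In a homogeneous basis, the coordinates $v_j$ of $v$ transform under M\"obius maps as $d_j$-differentials, where the $d_j$ are the degrees of $W$. Monodromy is always taken in the adjoint group. We write $\Mbar$ for the moduli space of stable rational curves marked by the legs and $\infty$.

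\begin{thm}[\cite{FFR,R1,R2,HKRW}]\label{th:known}\leavevmode
\begin{enumerate}
\item The Gaudin algebra is generated by the values of operators $\mathsf S_j(u)$. These are noncommutative differential polynomials of weight $d_j$ in the currents $\sum_a x^{(a)}/(u-z_a)$, $x\in\g$. The coefficients of $(u-z_a)^{-d_j}$ in the $\mathsf S_j(u)$ are basic Casimir elements of the $a$-th factor, of degrees $d_j$.
\item The joint eigenvalues $(v_j(u))$ of the $\mathsf S_j(u)$ on $\mathcal V(\dd)$ are exactly the monodromy-free opers with regular singularities at $z_1,\dots,z_n,\infty$ and residues prescribed by $\lambda_1,\dots,\lambda_n,\mu^*$.
\item The family of Gaudin algebras extends to $\Mbar$, and each member has a cyclic vector in $\mathcal V(\dd)$. The algebra of a nodal curve is generated by the algebras of its components. Their generators are limits of the $\mathsf S_j(u)$ in rescaled coordinates.
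\item At each real point of $\Mbar$ the spectrum is simple and the eigenlines are orthogonal.
\end{enumerate}
\end{thm}

\subsection{Blocks and contractions}
By Theorem~\ref{th:known}, the spectrum extends to a finite flat cover $\Sbar(\dd)\to\Mbar$. It is \'etale over the real points, hence over a general point of each boundary stratum. A \emph{component of $\dd$} will mean an irreducible component of $\Sbar(\dd)$. For one leg, $\Sbar(\lambda;\lambda)$ is a point. We write $l(O)=l(\dd)$ for a component $O$ of $\dd$.

Over the divisor where the legs in a set $J$ collide, the cover is
\[
\bigsqcup_\nu\ \Sbar\big((\lambda_a)_{a\in J};\nu\big)\times\Sbar\big(\nu,(\lambda_a)_{a\notin J};\mu\big).
\]
If $X$ and $Y$ are components of the two factors, then $X\times Y$ lies in a unique component $O=Y\circ X$ of $\dd$. We call $X$ a \emph{block} of $O$ on $J$, of \emph{weight} $\nu$ and \emph{size} $|J|$. We call $Y$ a \emph{contraction} of $O$ along $X$. Since $O$ is finite over the normal variety $\Mbar$, going down shows that every point of $O$ over this divisor lies in such a product $X\times Y\subset O$. The same holds for deeper strata, and the operation $\circ$ is associative.

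Depth is additive under $\circ$. By (T1), if a block consists of a smaller block $X$ and a set $E$ of further legs, then
\begin{equation}\label{eq:depth}
\text{its depth exceeds that of $X$ by at most }\sum_{a\in E}(\lambda_a+\lambda_a^*).
\end{equation}

A datum of depth zero has a single sheet. Using it to join two components $X,Y$ with outputs $\nu,\nu'$, we get a component $X\oplus Y$ with output $\nu+\nu'$. We call it their \emph{Cartan sum}. This operation is commutative and associative.

A \emph{bubble} is a component with output $0$. Adding a leg of weight $0$ to a datum pulls back the cover along the forgetful map, which does not change the set of components. So a bubble $B$ can be attached anywhere: $Y\circ(X\oplus B)=(Y\circ X)\oplus B$.

\begin{lemma}\label{le:crystal}
Let $B$ be the bubble obtained by joining components $R$ and $R'$ with outputs $\nu$ and $\nu^*$. Let $X$ be a component with output $\mu$. Then $X\oplus B$ is also obtained by joining $X\oplus R$ and $R'$ through the unique sheet of $(\mu+\nu,\nu^*;\mu)$.
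\end{lemma}

\begin{proof}
By the main theorem of \cite{HKRW}, transport along the real arc between the two bracketings of three legs is the associator in a category equivalent to the category of crystals. In the crystal $B(\mu)\otimes B(\nu)\otimes B(\nu^*)$, take the product of the highest, the highest and the lowest elements. It is a highest element of weight $\mu$. Its first two factors lie in $B(\mu+\nu)$, and its last two factors form $B(0)$.
\end{proof}

\subsection{Types}
Let $\pi$ be admissible. For $M\in\pi$ write $2\rho_M=\sum_{i\in M}c_i\alpha_i$. The elements $\sum_{i\in M}c_ie_i$, $2\rho_M$ and $\sum_{i\in M}f_i$ are Chevalley generators of a semisimple subalgebra $\Lg_\pi$. It has Cartan subalgebra $U_\pi$ and the same principal triple as $\Lg$. It is simple if $\g$ is simple, and a faithful weight in $U_\pi$ is faithful for $\g_\pi$.

Every subalgebra containing the triple has this form (cf.\ \cite{Dy}). Indeed, it lies in no proper parabolic subalgebra and has trivial centralizer, so it is semisimple. Its intersection with $\h^*$ is a Cartan subalgebra, and the triple is principal in it. Decomposing $p_{\pm1}$ into its root vectors gives generators as above.

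\begin{defn*}
The \emph{type} of an oper is the subalgebra generated by the principal triple and the values of $v$. The type of a component is the type of its general oper. An oper or a component is \emph{primitive} if its type is $\Lg$.
\end{defn*}

\begin{lemma}\label{le:type}\leavevmode
\begin{enumerate}
\item Components of $\dd$ of type contained in $\Lg_\pi$ exist only if $\pi$ is compatible with $\dd$. They are exactly the components of $\dd$ regarded as a datum for $\g_\pi$.
\item The type of $Y\circ X$ is contained in $\Lg_\pi$ if and only if the types of $X$ and $Y$ are.
\end{enumerate}
\end{lemma}

\begin{proof}
The connected subgroup with Lie algebra $\Lg_\pi$ is adjoint, since its center centralizes the principal triple. The dominant chamber of $\g_\pi$ is the intersection of $U_\pi$ with that of $\g$, and $\rho$ is the same for both. So the $\Lg_\pi$-opers in $S(\dd)$ form the spectrum for $\g_\pi$. This spectrum is finite and flat over the base, so it is a union of components. This proves (1).

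Limits of $\Lg_\pi$-opers are $\Lg_\pi$-opers, which gives one direction of (2). Over a real boundary point, distinct sheets have distinct limits. By the factorization for $\g_\pi$, the number of $\Lg_\pi$-sheets equals the number of pairs of $\Lg_\pi$-opers at this point. So each such pair is a limit of an $\Lg_\pi$-sheet.
\end{proof}

In particular, a component is primitive if it has a primitive block or contraction, or if the weights of its blocks span $\h^*$.

\subsection{Miura connections}\label{ss:miura}
We recall the following from \cite{Fr1,Fr2}. For $x\in\C$, put $\lambda_x=\lambda_a$ if $x=z_a$, and $\lambda_x=0$ if $x$ is unmarked. The opers in $S(\dd)$ over $z$ correspond bijectively to the monodromy-free connections
\begin{equation}\label{eq:miura}
\partial_u+p_{-1}-h(u),\qquad h(u)=\sum_x\frac{r_x}{u-x},\qquad r_x\in W\cdot\lambda_x,\qquad \sum_xr_x=\mu,
\end{equation}
where the sums are finite. These are the Miura opers given by the one-point Schubert cell at $\infty$. The elements $\lambda_x-r_x\in Q_+$ add up to $\delta$.

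The connection \eqref{eq:miura} is gauge equivalent to $\partial_u+\sum g_if_i$, where $g_i=\exp\int\langle h,\alpha_i^\vee\rangle$ is a rational function. So triviality of the monodromy at $x$ is expressed by iterated residues of the $g_i$. Write
\[
h=\frac{r_x}{u-x}+\xi_0+\xi_1(u-x)+\cdots.
\]
Then triviality is a polynomial condition on $\xi_0,\dots,\xi_{K-1}$, where $K$ is bounded in terms of $\g$ and $\lambda_x-r_x$. We need two of its consequences.
\begin{itemize}
\item[(M1)] Each $g_i$ has zero residue at $x$. If $\langle r_x,\alpha_i^\vee\rangle=-k-2$ with $k\ge0$, this expresses $\langle\xi_k,\alpha_i^\vee\rangle$ through $\xi_0,\dots,\xi_{k-1}$. For $k=0$ it says that $\langle\xi_0,\alpha_i^\vee\rangle=0$.
\item[(M2)] If $x$ is unmarked, then $(r_x,\xi_0)=0$. Indeed, the quadratic coefficient $\frac12(h,h)-(\rho,h')$ of the oper is regular at $x$.
\end{itemize}

\section{Averages over a component}\label{se:means}

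Fix a component $O$. Let $F(z)$ be an operator on $\mathcal V(\dd)$ which is polynomial in $z$ of degree at most $k$ and commutes with the Gaudin algebra at each $z$. The average of its eigenvalues over the sheets of $O$ is single-valued, locally bounded on $\C^n$ and $O(|z|^k)$ at infinity. Hence it is a polynomial of degree at most $k$.

For a set $J$ of legs, take a uniformly random sheet of $O$ over a real point where $J$ has collided, and let $\nu_J$ be the weight of its block. We put $\nu_\emptyset=0$, and write $1_J\in\{0,1\}^n$ for the indicator of $J$.

\begin{lemma}\label{le:moments}
Let $\varphi$ be a $W$-invariant polynomial of degree at most $k$. Then $\mathbb E\,\varphi(\nu_J+\rho)$ is a polynomial in $1_J$ of degree at most $k$.
\end{lemma}

\begin{proof}
The coefficient of $u^{-d_j-m}$ in the expansion of $\mathsf S_j(u)$ at $\infty$ is a polynomial in $z$ of degree $m$. At $z=1_J$, the function $u^{d_j}(u-1)^{d_j}\mathsf S_j(u)$ is a polynomial in $u$ of degree at most $d_j$. Its value at $u=1$ is the $j$-th Casimir element of the diagonal action on the legs in $J$. This value is therefore a linear combination, independent of $J$, of the coefficients with $m\le d_j$. Taking products, we get a polynomial family $F(z)$ of Gaudin operators, of degree at most $k$, such that $F(1_J)$ acts by $\varphi(\nu_J+\rho)$. Now let $z$ tend to $1_J$ along a real line.
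\end{proof}

\subsection{Depth and type are seen on small blocks}

\begin{lemma}\label{le:deep}
If $l(O)\ge p\ge 1$, then $O$ has a block $X$ with $l(X)\ge p$, of size at most $s(p)=2p|I||W|$.
\end{lemma}

\begin{proof}
Let $\omega_i^\vee$ be the fundamental coweights, and consider
\[
\prod_{i\in I}\ \prod_{w\in W}\ \prod_{k=0}^{p-1}\Big(\Big\langle\sum_{a\in J}\lambda_a-w\cdot\nu_J,\ \omega_i^\vee\Big\rangle-k\Big)^2.
\]
For each $i$, the pairing is an integer which is smallest at $w=1$, where it is the $i$-th depth coordinate of the block. So the product is positive exactly when the block has $l\ge p$. By Lemma~\ref{le:moments}, its expectation is a polynomial in $1_J$ of degree at most $s(p)$. This polynomial is nonzero when $J$ consists of all legs. Hence it is nonzero for some $J$ with $|J|\le s(p)$.
\end{proof}

\begin{lemma}\label{le:local}
Let $s_0=2\max_jd_j$. If all blocks of $O$ of size at most $s_0$ have type contained in $\Lg_\pi$, then so does $O$.
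\end{lemma}

\begin{proof}
Let $\ell$ be a homogeneous linear form on the centralizer of $p_1$ which vanishes on its intersection with $\Lg_\pi$. Then $\ell(v)$ is a $d$-differential for some $d\le s_0/2$. We must show that it is zero on $O$.

Fix a leg $a$. Choose the coordinate so that $z_a$ goes to $\infty$ and the output point goes to $0$. Let $x_b$, $b\ne a$, be the coordinates of the other legs. A coefficient $f$ of the polar part of $\ell(v)$ at the leg $a$ is the eigenvalue of a polynomial operator $F(x)$ of degree less than $d$. Let $F^*$ be obtained by taking adjoints of the coefficients of $F$. By Theorem~\ref{th:known}(4), $F^*(x)$ commutes with the Gaudin algebra for real $x$, hence for all $x$. So the average of $|f|^2$ over $O$ is a polynomial in real $x$ of degree at most $2d-2$.

Let all but at most $2d-2$ of the $x_b$ tend to $0$. The opers then tend to opers of blocks of size at most $s_0$ containing $a$, on which $f$ vanishes. Thus our polynomial vanishes on all coordinate subspaces of dimension at most $2d-2$, so it is zero. Hence $\ell(v)$ has no pole at any leg. Its only possible pole is at the output point and has order at most $d$. Therefore $\ell(v)=0$.
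\end{proof}

\subsection{Three legs}

\begin{lemma}\label{le:three}
Let $O$ have legs $0,a,b$. For weights $\kappa$ and $\kappa'$ of blocks of $O$ on $\{0,a\}$ and $\{0,b\}$, put $D=C(\lambda_0)+C(\mu)-C(\kappa)-C(\kappa')$.
\begin{enumerate}
\item For every $\kappa$ there is $\kappa'$ with $|D|\le2\|\Omega_{ab}\|$.
\item If $C(\kappa)$ and $C(\kappa')$ each take only one value, then the weight $\nu$ of every block of $O$ on $\{a,b\}$ satisfies $C(\nu)=C(\lambda_a)+C(\lambda_b)+D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(z_a-z_0)H_a=\Omega_{0a}+t\,\Omega_{ab}$, where $t$ is a coordinate on $\Mbar=\mathbb P^1$. Its eigenvalue is $x=\frac12(C(\kappa)-C(\lambda_0)-C(\lambda_a))$ at $t=0$, and $x'=\frac12(C(\mu)-C(\kappa')-C(\lambda_a))$ at $t=1$. Thus $D=2(x'-x)$. Along an eigenline over $[0,1]$, the derivative of the eigenvalue is at most $\|\Omega_{ab}\|$ in absolute value. This gives (1).

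In (2), the average of $(\Omega_{0a}+t\,\Omega_{ab}-x-tD/2)^2$ over $O$ is a polynomial in $t$ of degree at most $2$. It is nonnegative on $\mathbb R$ and vanishes at $0$ and $1$, so it is zero. Letting $t\to\infty$, we see that $\Omega_{ab}$ acts by $D/2$ there.
\end{proof}

\section{Cartan blocks}\label{se:cartan}

\begin{prop}\label{pr:cartan}
For every dominant weight $\lambda$ and every $p$ there is $m$ with the following property. Any component with at least $m$ legs of weight $\lambda$ has a block of depth zero on $p$ of these legs.
\end{prop}

We need a simple relative of the perceptron cycling theorem \cite{BL}.

\begin{lemma}\label{le:walk}
Let $F$ be a finite subset of a Euclidean space, and let $c\ne0$. The walks $x_0,x_1,\dots$ with $x_{k+1}-x_k\in F$ and $|x_{k+1}|^2-|x_k|^2=c$ have bounded length.
\end{lemma}

\begin{proof}
Take a counterexample with $F$ minimal. There is $q$ such that each such walk of length $q$ uses every element of $F$. A long walk has two stretches of length $q$ with the same sequence of steps, starting at $x_k$ and $x_{k'}$ with $k\ne k'$. A step $s$ from a point $x$ satisfies $2(x,s)+|s|^2=c$. Hence $x_k-x_{k'}$ is orthogonal to $F$. It also lies in the span of $F$, so it is zero. This contradicts $c\ne0$.
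\end{proof}

\subsection{Tubes}
A \emph{tube} of length $m$ is a component of a datum $(\nu_0,\lambda,\dots,\lambda;\nu_m)$ with one distinguished leg and $m$ further legs of weight $\lambda$. An ordering of these legs defines a maximally degenerate curve, on which they are joined to the distinguished leg one at a time. A \emph{path} is an ordering together with a point of the tube over this curve. It has intermediate weights $\nu_0,\dots,\nu_m$, and its \emph{steps} $\nu_k-\nu_{k-1}$ are weights of $V_\lambda$.

Any run of consecutive steps of a path lies in a unique tube, which we call a \emph{subtube}. Replacing the run by another path of the subtube gives again a path of the original tube. A block on the undistinguished legs of a subtube is a block of the original tube.

\subsection{Proof of Proposition~\ref{pr:cartan}}
Suppose that the statement fails. Passing to blocks, we find arbitrarily long tubes which have no block of depth zero on $p$ or more of their undistinguished legs. From now on, all tubes are subtubes of these.

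\medskip
\noindent\textbf{Step 1: steps can be permuted modulo a subspace.}
Consider sequences of tubes $T_n$ of lengths $m_n\to\infty$, with initial weights $\nu_0^n$, such that for each $\gamma\in P$ the sequence $|(\nu_0^n,\gamma)|$ is bounded or tends to infinity. Every sequence with $m_n\to\infty$ has such a subsequence. Let $\mathcal K$ be the real span of those $\gamma$ for which it is bounded. Choose the sequence so that $\dim\mathcal K$ is minimal, and let $\pr$ be the orthogonal projection to $\mathcal K$. Shortening the tubes, we may assume that $m_n=o(|(\nu_0^n,\gamma)|)$ for every $\gamma\in P\setminus\mathcal K$.

The vectors $\pr\nu_k$ with $k\le m_n/2$ are bounded uniformly over all paths of all $T_n$. Otherwise, subtubes starting at suitable $\nu_k$ would give a sequence with a smaller $\mathcal K$. Replace each $T_n$ by the subtube of the first half of a path. Since $\pr P$ is a lattice, all $\pr\nu_k$ now lie in a fixed finite set.

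The \emph{reduction} of a step $s$ is $s-\pr s$. Apply Lemma~\ref{le:three}(1) to two consecutive legs. It gives a path in which they are interchanged, and in which the old and new steps $s,s'$ of each leg satisfy $(\nu_k,s-s')=O(1)$. There are finitely many possible differences $s-s'$, so $s-s'\in\mathcal K$ when $n$ is large. Thus the reduced steps of a path can be permuted arbitrarily within $T_n$.

\medskip
\noindent\textbf{Step 2: the reduced steps can be made equal.}
Order the finitely many reduced steps by a generic linear function. Let $\beta$ be the largest one which occurs unboundedly many times in a single path, as $n$ and the path vary. There is $b$ such that no path has more than $b$ reduced steps larger than $\beta$.

For any $m$, Step~1 gives a path with $b+1$ disjoint runs of $m$ reduced steps $\beta$. If the subtube of a run has a path with some other reduced step, then this path has a reduced step larger than $\beta$, because their sum is $m\beta$. This cannot happen for all $b+1$ runs. So there are arbitrarily long subtubes in which all reduced steps of all paths equal $\beta$.

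\medskip
\noindent\textbf{Step 3: the Casimirs can be fixed.}
Take such a tube, of length $m$, and a uniformly random path in it. The number
\[
\eta_k=C(\nu_k)-C(\nu_0+k\beta)=|\pr(\nu_k+\rho)|^2-|\pr(\nu_0+\rho)|^2
\]
lies in a fixed finite set. By Lemma~\ref{le:moments}, averaged over the orderings, $\mathbb E\,\eta_k^2$ is a polynomial in $k$ of degree at most $4$. It is uniformly bounded for $k=0,\dots,m$ and vanishes at $0$. Hence it is $O(k/m)$.

For fixed $q$, the probability that $\eta_k\neq0$ for some $k\le q$ therefore tends to $0$ as $m\to\infty$. Given the subtube of the first $q$ steps, all its paths are equally likely, and there are at most $q!(\dim V_\lambda)^q$ of them. So for large $m$ some subtube of length $q$ satisfies
\begin{equation}\label{eq:frozen}
C(\nu_k)=C(\nu_0+k\beta)\quad\text{for all paths and all }k.
\end{equation}
This property passes to subtubes. Choosing two distant indices with the same $\pr\nu_k$, we obtain tubes of arbitrarily large length $q$ which satisfy \eqref{eq:frozen} and $\nu_q=\nu_0+q\beta$.

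\medskip
\noindent\textbf{Step 4: conclusion.}
In such a tube, the weight $\kappa$ of any block on $k$ undistinguished legs satisfies
\begin{equation}\label{eq:cas}
C(\kappa)=kC(\lambda)+k(k-1)|\beta|^2.
\end{equation}
This follows by induction from Lemma~\ref{le:three}(2). Apply it to the distinguished leg, a sub-block of size $k-1$, and the remaining leg of the block. By \eqref{eq:frozen}, its hypothesis holds and $D=2(k-1)|\beta|^2$.

Choose nested blocks of sizes $1,\dots,q$ on the undistinguished legs, with weights $\kappa_1,\dots,\kappa_q$. Joining them to the distinguished leg and using (T1), we see that $V_{\kappa_k}$ has a weight in $k\beta+\mathcal K$, and that $V_{\kappa_q}$ has the weight $q\beta$. Let $\beta_+$ be the dominant conjugate of $\beta$. Put
\[
\epsilon_k=\kappa_k-k\beta_+,\qquad t_k=(\beta_+,\epsilon_k),\qquad c=C(\lambda)-C(\beta_+).
\]
Then $t_k\ge0$, because $\beta\perp\mathcal K$. Also, $\epsilon_q$ is a nonnegative combination of simple roots. Equation \eqref{eq:cas} becomes
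\[
C(\epsilon_k)+2kt_k=kc.
\]

As $C\ge-|\rho|^2$, the $t_k$ are bounded and $\epsilon_k=O(\sqrt k)$. The increments of $\epsilon_k$ lie in a fixed finite set. Subtracting consecutive equations gives $k(t_{k+1}-t_k)=O(\sqrt k)$. Hence $t_k$ equals a constant $t$ for $k\ge k_0$. Here $k_0$ is independent of $q$, and $t$ lies in a fixed finite set. For $q$ large, Lemma~\ref{le:walk} applied to $\epsilon_k+\rho$ gives $c=2t$. So $C(\epsilon_q)=0$.

Since $(\epsilon_q,\rho)\ge0$, this forces $\epsilon_q=0$, and then $t=c=0$. Now $q\beta_+=\kappa_q$, so $\lambda-\beta_+$ is a nonnegative combination of simple roots. From $0=c=(\lambda-\beta_+,\lambda+\beta_++2\rho)$ we get $\beta_+=\lambda$. Thus the block of size $q$ has depth zero, a contradiction.\qed

\section{Dilute data}\label{se:dilute}

Let $\theta_1,\dots,\theta_e$ be linearly independent dominant weights with complex span $U$. Put $\theta=\sum\theta_s$ and $L=\{i\in I\mid\langle\theta,\alpha_i^\vee\rangle=0\}$. Consider a datum whose legs consist of \emph{spectators}, at least $m$ of each weight $\theta_s$, and a set $E$ of other legs with arbitrary weights. We call it \emph{dilute} if $m\ge m_0(|E|,\delta)$, for a function $m_0$ large enough for the arguments below. This function does not depend on the weights of the legs in $E$.

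\subsection{A dimension count}

\begin{lemma}\label{le:jets}
Let $\Xi\subset\C$ be finite, and let $m\ge(K+1)|\Xi|+2$. Send $m$ distinct ordered points $z_a\in\C\setminus\Xi$ to the first $K$ Taylor coefficients of $\sum_a1/(u-z_a)$ at all points of $\Xi$. This map to $\C^{K|\Xi|}$ is flat and surjective, with irreducible fibers. The same holds for the family of these maps as $\Xi$ varies.
\end{lemma}

\begin{proof}
Put $f=\prod(u-z_a)$ and $g=\prod_{x\in\Xi}(u-x)^{K+1}$. The Taylor coefficients of $f'/f$ determine $f$ modulo $g$, up to an arbitrary nonzero scalar at each $x$. The monic polynomials of degree $m$ in a given invertible class modulo $g$ form an affine space. They span a base-point-free linear system which contains $g$ and $ug$, and so defines a birational map of $\mathbb P^1$ onto its image. By the uniform position theorem \cite[Ch.~III, \S1]{ACGH}, a general member has simple roots, and their monodromy group is $S_m$. Hence all fibers are irreducible of dimension $m-K|\Xi|$. The source and target are smooth, so the map is flat.
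\end{proof}

Let $h$ be as in \eqref{eq:miura}. A spectator is \emph{free} if the residue of $h$ there equals its weight. The other marked points and the unmarked poles of $h$ are \emph{special}. The number of special points is at most $|E|+\sum l_i$. Take $K$ as in Section~\ref{ss:miura} for all of them. The \emph{jets} of $h$ are the first $K$ Taylor coefficients, at each special point, of the part of $h$ coming from the free spectators. They lie in $U$. We denote by $h^\perp$ the component of $h$ orthogonal to $U$.

\begin{prop}\label{pr:dilute}
Let $O$ be a component of a dilute datum, and let $h$ correspond to a general oper in $O$.
\begin{enumerate}
\item Any change of the positions of the free spectators which preserves the jets, with the special points and their residues fixed, gives an oper in $O$.
\item If $x$ is marked and $r_x\in U$, then $r_x=\lambda_x$.
\item If $x$ is an unmarked pole and $r_x\in U$, then $r_x=-2\rho_M$ for some $M\subset I$. The coroots $\alpha_i^\vee$, $i\in M$, have the same restriction to $U$, and they vanish on $h^\perp(x)$.
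\item If $U=\h^*$, then $O$ is the only component of the datum.
\end{enumerate}
\end{prop}

\begin{proof}
There are finitely many patterns of residues in \eqref{eq:miura}. For a fixed pattern, the positions of all points, subject to the no-monodromy conditions, form a variety. It maps to $S(\dd)$ with finite fibers. So, for some pattern, this variety has an $n$-dimensional component $\mathcal Z$ dominating $O$, where we regard $O$ as a cover of the configuration space.

Let $\Xi$ be the set of special points. The conditions involve only the positions of these points and the jets. By Lemma~\ref{le:jets}, $\mathcal Z$ is the full preimage of an irreducible closed subvariety $\mathcal Z'$ of the space of positions and jets. This proves (1). If $n_1$ of the special points are marked, then
\[
\dim\mathcal Z'=n_1+Ke|\Xi|.
\]

Call an unmarked pole \emph{visible} if $(r_x,\theta)\ne0$, and let $q$ be the number of visible poles. An invisible pole has residue $w\cdot0$ supported in $L$, so $w$ lies in the parabolic subgroup $W_L$. The connection $\partial_u+\sum_{i\in L}g_if_i$ is a quotient of $\partial_u+\sum_{i\in I}g_if_i$, so it is monodromy-free. Hence the restriction of $h$ to the coroots in $L$ is a connection of the form \eqref{eq:miura} for the semisimple Lie algebra with nodes $L$. As its marked points we can take the $n_1+q$ marked or visible special points. The invisible poles are then its unmarked poles. Since the spectrum has finite fibers, the positions of these $n_1+q$ points leave finitely many possibilities for the others.

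Thus the image of $\mathcal Z'$ in the space of positions has dimension at most $n_1+q$. So a general fiber of $\mathcal Z'$ has codimension at most $q$ in the space of jets. But (M2) gives $q$ independent affine equations on the jets, one at each visible pole. We conclude that the image has dimension exactly $n_1+q$, and that
\begin{itemize}
\item[$(*)$] over a general point of the image, all jets satisfying (M2) at the visible poles belong to $\mathcal Z'$.
\end{itemize}

Suppose that $r_x\in U$ and $\langle r_x,\alpha_i^\vee\rangle<0$. This number is at most $-2$, because $r_x+\rho$ is regular. Since $\alpha_i^\vee$ is nonzero on $U$, (M1) is a nontrivial condition on the jet at $x$. By $(*)$ this is impossible for marked $x$, which proves (2).

For unmarked $x$, it is possible only if $\langle r_x,\alpha_i^\vee\rangle=-2$. Write $r_x=w\cdot0$, and let $M$ be the set of left descents of $w$. We have shown that $\langle w\rho,\alpha_i^\vee\rangle=-1$ for $i\in M$. Let $w_M$ be the longest element of $W_M$, and put $w'=w_Mw$. Then $w'^{-1}$ takes the simple roots in $M$ to a set $M'$ of simple roots. Hence $w=w'w_{M'}$, and the lengths add. So every left descent of $w'$ lies in $M$. As $w'$ has no left descent in $M$, we get $w'=1$ and $r_x=-2\rho_M$.

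By $(*)$ and (M1), each $\alpha_i^\vee$ with $i\in M$ vanishes on all $\xi_0\in h^\perp(x)+U$ orthogonal to $r_x$. So it vanishes on $h^\perp(x)$ and on $U\cap r_x^\perp$. Its value on $r_x$ is $-2$. This proves (3).

If $U=\h^*$, then (2) and (3) determine the pattern. All marked points have residue $\lambda_x$, and there are $l_i$ unmarked poles with residue $-\alpha_i$. They are all visible, so $\mathcal Z'$ dominates the space of positions. It is then determined by $(*)$. This proves (4).
\end{proof}

\subsection{Reservoirs}

\begin{defn*}
A \emph{reservoir} of capacity $m$ is a block which is a Cartan sum of smaller blocks, $m$ of each weight $\theta_s$. The family $\theta_1,\dots,\theta_e$ is \emph{available} in a sequence of components $O_n$ if there is $b$ with the following property. For each $m$ and all large $n$, the component $O_n$ has a reservoir of capacity $m$ whose summands have size at most $b$.
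\end{defn*}

\begin{prop}\label{pr:reservoir}
Let $\Lambda$ be any finite set of dominant weights. Let $O_n$ be primitive components with leg weights in $\Lambda$ and $l(O_n)\to\infty$. Then some basis of $\h^*$ is available in a subsequence.
\end{prop}

\begin{proof}
Some nonzero $\lambda\in\Lambda$ occurs unboundedly often. By Proposition~\ref{pr:cartan}, it is available in a subsequence. Choose a subsequence and an available family $\theta_1,\dots,\theta_e$ with $e$ maximal, and let $b$ be as in the definition.

By a \emph{dilute block} of $O_n$ we mean a component of a dilute datum obtained as follows. We take a block of $O_n$ and contract disjoint sub-blocks, of size at most $b$ and weights $\theta_s$, to spectators. All residues of all dilute blocks lie in one finite set. So we can use one value of $K$ for all of them.

\medskip
\noindent\textbf{Step 1:} \emph{there is $b_1$ such that a general $h$ in any dilute block has at most $b_1$ residues outside $U$.}

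For a residue $r$, let $r^+$ be the element of $W_L\cdot r$ which is dominant on $L$. Fix $k>K$ such that all the weights $r^++k\theta$ are dominant. Increase $m_0$ by $2k(|E|+\sum l_i)$. Let $\Xi_0$ be the set of special points with $r_x^+\notin U$.

For each $x\in\Xi_0$ and each $s$, move $2k$ free spectators of weight $\theta_s$ to the roots of
\[
(u-x)^k=s\,\varepsilon^{k}\qquad\text{and}\qquad(u-x)^k=s\,\varepsilon^{2k}.
\]
They contribute nothing to the jet at $x$, because $k>K$. Their contributions to the other jets converge as $\varepsilon\to0$. By Lemma~\ref{le:jets}, we can place the remaining free spectators so that all jets are unchanged, and so that these spectators converge to distinct nonspecial points. By Proposition~\ref{pr:dilute}(1), we stay in the same component.

In the limit, $h$ has residue $r_x+2k\theta$ at $x$. In the coordinate $(u-x)/\varepsilon$, its limit has residue $r_x+k\theta$ at $0$. So at each $x\in\Xi_0$ we get two nested blocks, of weights $r_x^++k\theta$ and $r_x^++2k\theta$. The larger one is the Cartan sum of the smaller one and $k$ spectators of each weight. Regarded as blocks of $O_n$, the larger ones are disjoint and have bounded size.

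Suppose that $|\Xi_0|$ is unbounded. Along a subsequence we then get unboundedly many such blocks with the same $r^+$. Contract them and apply Proposition~\ref{pr:cartan}. This shows that $\theta_1,\dots,\theta_e,r^++k\theta$ is available, contrary to the maximality of $e$. Hence $|\Xi_0|$ is bounded.

Any other residue outside $U$ has the form $r^++w\rho-\rho$, with $r^+\in U$ and $1\ne w\in W_L$. Let $\chi$ be the sum of the positive coroots of $L$. It takes a negative integer value on such a residue, and it vanishes on $U$. Its value on the sum of all residues is nonnegative, since this sum is dominant. As $|\Xi_0|$ is bounded, the number of these residues is bounded too.

\medskip
\noindent\textbf{Step 2:} \emph{there is $p$ such that, if a dilute block $X$ has $l(X)\ge p$, then $U=U_\pi$ for an admissible $\pi$, and $X$ has type contained in $\Lg_\pi$.}

The points with residue outside $U$ contribute a bounded amount to the depth. By Proposition~\ref{pr:dilute}(2),(3), the rest of the depth comes from unmarked poles with residues $-2\rho_M\in U$. If $p$ is large, each $i\in I$ belongs to $M$ for more than $b_1$ of these poles. The function $\langle h^\perp,\alpha_i^\vee\rangle$ vanishes at each of them and at $\infty$. It has at most $b_1$ poles, all simple. Hence $h^\perp=0$.

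The sets $M$ which occur cover $I$. Suppose that two of them, $M$ and $M'$, meet. The number $\langle2\rho_{M'},\alpha_i^\vee\rangle$ is the same for all $i\in M$. It equals $2$ for $i\in M'$ and is nonpositive otherwise. So $M\subset M'$, and by symmetry $M=M'$.

Thus these sets form a partition $\pi$. We have $U\subset U_\pi$, and $U$ contains the $|\pi|$ independent vectors $\rho_M$. So $U=U_\pi$ and $\pi$ is admissible. Since $h$ takes values in $U_\pi$, it defines an $\Lg_\pi$-oper.

\medskip
\noindent\textbf{Step 3:} \emph{for large $n$, the type of $O_n$ is contained in $\Lg_\pi$.}

Fix a large $m$, and then take $n$ much larger. Write $O_n=O'\circ R$, where $R$ is a reservoir of capacity $m$. The size of $R$ is bounded independently of $n$, so $l(O')$ is large.

Let $X$ be either a summand of $R$ or a block of $O'$ of size at most $s_0$. Apply Lemma~\ref{le:deep} to $O'$ in the first case, and to its contraction along $X$ in the second. Join the resulting block with $R$ and $X$. This gives a block of $O_n$ containing $R$ and $X$, with at most $s_0+s(p)$ legs outside $R$. Contract the summands of $R$ other than $X$ to spectators.

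The result has $l\ge p$. Its number of other legs is bounded independently of $m$, and so is its depth, by \eqref{eq:depth}. So it is a dilute block if $m$ is large. By Step~2 and Lemma~\ref{le:type}, $U=U_\pi$ and the type of $X$ is contained in $\Lg_\pi$.

By Lemma~\ref{le:local}, the type of $O'$ is contained in $\Lg_\pi$. By Lemma~\ref{le:type}, the same holds for $R$, and then for $O_n$. Since $O_n$ is primitive, $U=\h^*$.
\end{proof}

\section{Proof of Theorem A}\label{se:A}

\subsection{Removing and adding bubbles}

\begin{lemma}\label{le:split}
Let $\Lambda$ be any finite set of dominant weights, and let $G$ be a bubble. Let $O$ be a primitive component with leg weights in $\Lambda$ and with $l(O)$ large in terms of $\Lambda$ and $G$. Let $J$ be a set of legs of $O$ with the same weights as the legs of $G$. Then $O=O'\oplus G$, with $G$ placed on $J$.
\end{lemma}

\begin{proof}
Otherwise, take a sequence of counterexamples with $l\to\infty$. By Proposition~\ref{pr:reservoir}, some basis of $\h^*$ is available in a subsequence. Fix a large $m$. In a late term $O$, take a reservoir of capacity $m$ disjoint from $J$. This is possible because summands meeting $J$ can be dropped. Contract the reservoir, apply Lemma~\ref{le:deep}, and join the resulting block with $J$ and the reservoir. As in Step~3 above, we get a dilute block $X$ containing the legs $J$. Its depth $\delta$ is bounded independently of $m$, and we can arrange that $\delta-\sum_{a\in J}\lambda_a\in Q_+$.

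Remove the legs $J$ from the datum of $X$, keeping the output. Divide the remaining legs into two sets, each with about half of the spectators of each weight. By (T1), applied to the two Cartan sums, the new datum has a component $X'$. Proposition~\ref{pr:dilute}(4) gives $X=X'\oplus G$. So $G$ splits off from $O$, a contradiction.
\end{proof}

\begin{lemma}\label{le:stable}
Let $\lambda$ be faithful and $k\ge1$. There is a primitive bubble $B$, with all legs of weight $\lambda$, having the following property. If $X,X'$ are components of one datum with at most $k$ legs and $\sum l_i\le k$, then $X\oplus B=X'\oplus B$. The weights of this datum may be arbitrary.
\end{lemma}

\begin{proof}
Choose a basis of $\h^*$ consisting of dominant weights $\theta_s\in Q$. By (T3), each $\theta_s$ and each $\theta_s^*$ is the output of a component with legs of weight $\lambda$. Let $R$ and $R'$ be the corresponding reservoirs of a large capacity $m$, and join them into a bubble $B$. It is primitive, because the weights of its blocks span $\h^*$.

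By Proposition~\ref{pr:dilute}(4), applied with the summands of $R$ contracted, $X\oplus R=X'\oplus R$. Now use Lemma~\ref{le:crystal}.
\end{proof}

For the rest of this section, $\Lambda$ consists of faithful weights, and all data have leg weights in $\Lambda$ unless a contraction is made.

\begin{lemma}\label{le:split2}
Let $G$ be a component with output $\kappa$. Let $O$ be a primitive component with output $\mu$, such that $\mu-\kappa$ is dominant and $l(O)$ is large in terms of $\Lambda$ and $G$. Let $J$ be a set of legs of $O$ with the same weights as the legs of $G$. Then $O=O'\oplus G$, with $G$ placed on $J$ and $O'$ primitive.
\end{lemma}

\begin{proof}
Let $\lambda$ be the most frequent leg weight of $O$. Consider the dominant weights $\mu'$ with $V_\mu\subset V_{\mu'}\otimes\bigotimes_{a\in J}V_{\lambda_a}$. The differences $\mu-\kappa-\mu'$ lie in a finite subset of $Q$ depending only on $G$. By (T2) and (T3), there is $k$, independent of $\mu$, such that $V_\lambda^{\otimes k}$ has a nonzero invariant and $V_{\mu-\kappa}\subset V_{\mu'}\otimes V_\lambda^{\otimes k}$ for all such $\mu'$.

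Let $B_1$ be a bubble with $k$ legs of weight $\lambda$. Let $B$ be given by Lemma~\ref{le:stable}, for a bound which is large in terms of $G$, $\lambda$ and $k$. By Lemma~\ref{le:split}, $O=O_1\oplus B_1\oplus B$, with both bubbles placed outside $J$. Write $O_1=X\circ X_0$, where $X_0$ is a block on all the legs outside $J$, of some weight $\mu'$.

Choose a component $X'$ of $(\mu',\lambda,\dots,\lambda;\mu-\kappa)$, with $k$ legs of weight $\lambda$. Then $X\oplus B_1$ and $X'\oplus G$ are components of the same datum. Its number of legs and its depth are bounded in terms of $G$, $\lambda$ and $k$. So they become equal after adding $B$. Hence $O=(X'\circ X_0)\oplus B\oplus G$. The component $O'=(X'\circ X_0)\oplus B$ is primitive because $B$ is.
\end{proof}

\subsection{Existence and uniqueness of the primitive component}

\begin{thm}\label{th:prim}
If $l(\dd)$ is large in terms of $\g$ and $\Lambda$, then $\dd$ has exactly one primitive component.
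\end{thm}

\begin{proof}
Up to renumbering of the legs, the data (including the empty one) form a monoid $\overline\Sigma$. We add two data by taking the union of the legs and adding the outputs. This monoid consists of the lattice points of a rational polyhedral cone, so it is finitely generated. Let $\Sigma$ be the submonoid of data with $\mathcal V(\dd)\ne0$.

Every $\dd\in\overline\Sigma$ has a positive multiple in $\Sigma$. Indeed, $\mu$ lies in the convex hull of the $W$-orbit of $\sum\lambda_a$. So, for some $k$, the weight $k\mu$ is a sum of $k$ elements of this orbit, and (T2) applies repeatedly. It follows that $\Sigma$ is finitely generated and that $\overline\Sigma=F+\Sigma$ for a finite set $F$.

\medskip
\noindent\textbf{Existence.} By (T2) and (T3), for each $\lambda\in\Lambda$ there is a datum $\mathbf b_\lambda=(\lambda,\dots,\lambda;0)$ with $F+\mathbf b_\lambda\subset\Sigma$. Let $B_\lambda$ be a primitive bubble with legs of weight $\lambda$, as in Lemma~\ref{le:stable}, and let $\mathbf b'_\lambda$ be its datum. If $l(\dd)$ is large and $\lambda$ is the most frequent leg weight, then $\dd-\mathbf b_\lambda-\mathbf b'_\lambda\in\overline\Sigma$. So $\dd-\mathbf b'_\lambda\in\Sigma$ has a component $X$, and $X\oplus B_\lambda$ is a primitive component of $\dd$.

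\medskip
\noindent\textbf{Uniqueness.} Suppose that $l(\dd_j)\to\infty$ and that each $\dd_j$ has primitive components $O_j\ne O_j'$. Fix generators of $\Sigma$ and one component for each generator. Write each $\dd_j$ as a sum of generators. Passing to a subsequence, we may assume that the multiplicity of each generator is nondecreasing in $j$. Then the number of legs of some weight $\lambda$ tends to infinity. Discarding initial terms, we may assume that $l(\dd_1)$ and the number of legs of weight $\lambda$ in $\dd_1$ are large.

Using Lemma~\ref{le:split2}, split off the generators in $\dd_j-\dd_1$ one at a time, on the same legs for $O_j$ and for $O_j'$. Each intermediate datum lies in $\dd_1+\Sigma$, so the lemma applies at every step. Then split off $B_\lambda$. We obtain
\[
O_j=X_j\oplus G_j,\qquad O_j'=X_j'\oplus G_j,
\]
where $X_j$ and $X_j'$ are components of the fixed datum $\dd_1-\mathbf b'_\lambda$. The component $G_j$ has $B_\lambda$ as a summand, so it is primitive. Also $l(G_j)\to\infty$.

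Let $B$ be the bubble of Lemma~\ref{le:stable} for $\lambda$ and this fixed datum. By Lemma~\ref{le:split}, $B$ splits off from $G_j$ for large $j$. Since $X_j\oplus B=X_j'\oplus B$, we get $O_j=O_j'$, a contradiction.
\end{proof}

By Lemma~\ref{le:type}, the components of $\dd$ of type $\Lg_\pi$ are its primitive components for $\g_\pi$. The depth coordinates for $\g_\pi$ are large when those for $\g$ are. So Theorem~A follows by applying Theorem~\ref{th:prim} to each $\g_\pi$ and the set $\Lambda\cap U_\pi$.

\section{Proof of Theorem B}\label{se:B}

Part (2) follows from part (1). Indeed, under its hypothesis only the partition into singletons is compatible, and $\Gamma_\pi$ is trivial. To prove (1), replace $\g$ by $\g_\pi$. We may thus assume that $O=O_\pi$ is the primitive component, and we write $\Gamma=\Gamma_\pi$. If an oper is fixed by a diagram automorphism, its type lies in the fixed subalgebra. So $\Gamma$ acts freely on primitive opers.

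\subsection{Double transitivity}
Let $x$ be a primitive oper, and let $y$ be an oper of type $\Lg_{\pi'}$ with the same marked points. The pair $(x,y)$ is an oper for $\Lg\oplus\Lg_{\pi'}$. Its type maps onto both simple summands. The automorphisms of $\Lg$ fixing the principal triple are the diagram automorphisms. So Goursat's lemma gives the following alternative:
\begin{itemize}
\item[$(**)$] either $(x,y)$ is primitive for $\g\oplus\g_{\pi'}$, or $y=\sigma x$ for a diagram automorphism $\sigma$.
\end{itemize}

The fiber square of $S(\dd)$ is the spectrum for $\g\oplus\g$ with faithful leg weights $(\lambda_a,\lambda_a)$ and output $(\mu,\mu)$. By $(**)$, its primitive sheets are the pairs of sheets of $O$ lying in different $\Gamma$-orbits. By Theorem~\ref{th:prim}, they form one component. Hence the Galois group is doubly transitive on the set of $\Gamma$-orbits.

\subsection{A transposition}
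Let $\lambda$ be the most frequent leg weight, and let $J=\{1,2,3\}$ be three legs of this weight. Choose $i$ with $c=\langle\lambda,\alpha_i^\vee\rangle>0$. For a datum of depth $\alpha_i$, each root $t$ of the Bethe equation
\begin{equation}\label{eq:one}
\sum_a\frac{\langle\lambda_a,\alpha_i^\vee\rangle}{t-z_a}=0
\end{equation}
gives an oper, and distinct roots give distinct opers. The datum $(\lambda,\lambda,\lambda;3\lambda-\alpha_i)$ has two sheets, given by the critical points of $(t-z_1)(t-z_2)(t-z_3)$. The eigenvalue of $H_1$ is a M\"obius function of $t$. So the discriminant of this cover has a simple zero at the cross-ratio $\tau_0$ for which $z_1,z_2,z_3$ are the cube roots of unity.

Take the point of $\Mbar$ where $J$ has collided with cross-ratio $\tau_0$, and where the rest of the curve is a general real point $z'$. The points of $\Sbar(\dd)$ above it are pairs $y=(y_J,y')$. Over a small neighborhood, $\Sbar(\dd)$ is a disjoint union of finite flat pieces $S_y$. Let $\Delta_y$ be the discriminant of $S_y$.

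By Theorem~\ref{th:prim}, with $3\lambda-\alpha_i$ added to $\Lambda$, we can choose $x=(x_J,x')$ such that $x_J$ is the ramification point just described and $x'$ is primitive. Then $S_x$ is a double cover contained in $O$, and $\mathcal B=\{\Delta_x=0\}$ is a smooth hypersurface. A small loop around a general point of $\mathcal B$ interchanges the two sheets of each $S_{\sigma x}$, $\sigma\in\Gamma$. The next lemma shows that it fixes all other sheets.

\begin{lemma}
If $l(\dd)$ is large and $y\notin\Gamma x$, then $\Delta_y$ does not vanish identically on $\mathcal B$.
\end{lemma}

\begin{proof}
Suppose first that $y'=\sigma x'$ for a diagram automorphism $\sigma$. Then $\sigma$ fixes $\mu$ and the weights of all legs outside $J$, which include $\lambda$. So $\sigma\in\Gamma$, and $y_J$ has output $\sigma(3\lambda-\alpha_i)$. The only such point over $\tau_0$ is $\sigma x_J$. Thus $y=\sigma x$, which is excluded.

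By $(**)$, the pair $(x',y')$ therefore lies in a primitive component $\widetilde O$ for some $\g\oplus\g_{\pi'}$. The leg weights of $\widetilde O$ lie in a fixed finite set, and $l(\widetilde O)$ is large. The faithful weight $(\lambda,\lambda)$ occurs many times.

By (T3), there is a bubble with legs of weight $(\lambda,\lambda)$ obtained by joining two components with output $(2\rho,0)$. By Lemma~\ref{le:split}, it splits off from $\widetilde O$. Attach it to the leg obtained by contracting $J$, and apply Lemma~\ref{le:crystal}. We find that $\widetilde O$ has a block which is the Cartan sum of this leg and a block of weight $(2\rho,0)$.

Assume now that $\Delta_y$ vanishes on $\mathcal B$. Move $z'$ to a real boundary point so that $(x',y')$ is carried to a point exhibiting this block. Since $\widetilde O$ is irreducible, we can do this along a path over which the spectra containing $x'$ and $y'$ are \'etale. The pieces $S_x,S_y$ and the smooth hypersurface $\mathcal B$ continue along the path. By the identity theorem, $\Delta_y$ still vanishes on $\mathcal B$ at its end.

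Smooth only the node separating $J$ from the rest. This gives a two-parameter family of curves, on one component of which lie $z_1,z_2,z_3$ and a node $z_4$ near $\infty$. Let $\tau$ be the cross-ratio of $z_1,z_2,z_3,\infty$.

For $y$, the weight at $z_4$ is $0$. So on this family $S_y$ depends only on $\tau$, and locally $\Delta_y$ can vanish only for $\tau=\tau_0$. For $x$, the weight at $z_4$ is $2\rho$ and the depth is $\alpha_i$. At $\tau=\tau_0$, equation \eqref{eq:one} becomes
\[
3c\,t^2(t-z_4)+2(t^3-1)=0.
\]
For large finite $z_4$, its two small roots are distinct. So $\Delta_x$ vanishes at the center of the family, but not identically on $\tau=\tau_0$. Its zero set is a curve, which must then contain nearby points with $\tau\ne\tau_0$. At such points $\Delta_y\ne0$, a contradiction.
\end{proof}

The pieces $S_{\sigma x}$ are pairwise distinct, because $x'$ is primitive. So our loop acts on the set of $\Gamma$-orbits as a transposition. A doubly transitive group containing a transposition is the full symmetric group. This proves Theorem~B.

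\section{Quadratic Hamiltonians and Schubert problems}\label{se:app}

\subsection{Proof of Theorem C}
Having the same eigenvalue of $H_a$ is a Galois-invariant equivalence relation on the sheets. By Theorem~B(2), either all the eigenvalues are distinct or $H_a$ is scalar for all $z$. In the first case the theorem follows.

In the second case, each $\Omega_{ab}$ is scalar on $\mathcal V(\dd)$. But $V_{\lambda_a}\otimes V_{\lambda_b}$ has a summand $V_\nu$ with $C(\nu)<C(\lambda_a+\lambda_b)$. Replace the legs $a,b$ by one leg of weight $\nu$ or $\lambda_a+\lambda_b$, and drop it if its weight is $0$. By Theorem~\ref{th:prim} for an enlarged $\Lambda$, both new data have nonempty spectrum when $l(\dd)$ is large. So $\Omega_{ab}$ has two different eigenvalues, a contradiction.\qed

\subsection{Proof of Theorem D}
Regard the partitions as weights of $\mathfrak{sl}_d$. The inequalities in the statement say that $l(\dd)\ge N$. For $d=2$ there is no proper $U_\pi$. For $d\ge3$, every proper $U_\pi$ with $\pi$ admissible consists of self-dual weights, by the list in the Introduction. So Theorem~B(2) applies.

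By \cite{MTV}, the spectrum over $z$ is the intersection of the given Schubert varieties for the flags osculating at $z_1,\dots,z_n,\infty$. This identification is algebraic in $z$, and the intersection is transverse for real $z$. Hence the monodromy group over the osculating flags is the full symmetric group. It is a subgroup of the Galois group for general flags.\qed

\end{document}
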